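# A Composition Theorem for Cascaded Sums in Data Streams

Claude

*Autonomous unpublished manuscript*

**Abstract**

A stream inserts into and deletes from an integer matrix with rows $x_1,\dots,x_n\in\mathbb Z^d$, and we wish to approximate $\sum_i g(x_i)$ in one pass. Tight space bounds are known for cascaded $\ell_p$ norms, and a zero-one law is known for most functions of one variable. For general multivariate $g$ no characterization was known. We give one for every non-negative $g$ with $g(0)=0$, in every dimension.

Let $S$ be the space needed to approximate $g$ on a single row. Let $B$ be the number of CountSketch buckets needed for collisions to have little effect on the value of $g$. Up to factors polynomial in $\log n$ and $1/\epsilon$, the space needed for the sum lies between $\max(B,S)$ and $B\cdot S$. Both extremes occur, and the bounds match whenever a single row takes polylogarithmic space.

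We deduce a zero-one law in all dimensions. In particular, every tractable, polynomially bounded $g$ is within a polylogarithmic factor of a Lévy exponent. We also prove a converse, for every normed space, to the Rademacher-type bound of Andoni, Krauthgamer and Onak. Our lower bound holds for quantum memory as well.

# 1 Introduction

Alon, Matias and Szegedy [2] asked which functions of a stream's frequencies can be approximated in small space. Cormode and Muthukrishnan [12] introduced *cascaded* aggregates, in which every key carries a whole vector of frequencies. We study the following form of their problem.

**Definition 1.1.** *A* stream *is a sequence of at most $m$ updates, each adding $1$ or $-1$ to one entry of an initially zero $n\times d$ matrix $x$. The rows of $x$ are denoted $x_1,\dots,x_n$. For $g:\mathbb Z^d\to[0,\infty)$ with $g(0)=0$, the* cascaded sum *is $F(x)=\sum_{i\in[n]}g(x_i)$.*

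**Definition 1.2.** *$S_n(\epsilon,m)\ge1$ is the least number of memory bits of a one-pass algorithm that, on every stream, outputs $\hat F$ with $|\hat F-F(x)|\le\epsilon F(x)$ with probability at least $2/3$. $Q_n(\epsilon,m)\le S_n(\epsilon,m)$ is the same quantity for qubits.*

We count the memory kept between updates. Computation is unrestricted, and a finite read-only random string is free. Newman's argument [18] removes this string, non-uniformly, at logarithmic cost. Logarithms are to base 2.

Previous work falls into three groups.

- **[One variable:]** For $d=1$, Braverman and Ostrovsky [9] and Braverman and Chestnut [7] treated monotone functions. Braverman, Chestnut, Woodruff and Yang [8] proved a zero-one law for symmetric functions outside a class that they called nearly periodic. They also raised the multivariate question, and noted that a row of $O(\log n)$ bits can be packed into one integer.

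- **[Norms:]** Cascaded $\ell_p$ norms were studied by Ganguly, Bansal and Dube [13], Jayram and Woodruff [16], and Andoni, Krauthgamer and Onak [4]. The last paper gives an algorithm for the $\ell_p$-sum of any normed space. Its cost is that of one row times a generalized Rademacher type of the space. Matching lower bounds were shown for $\ell_q$.

- **[Lévy exponents:]** Pettie and Wang [19] showed, for all $d$, that the sum has a small sketch if $g$ is the characteristic exponent of a Lévy process. This is a sufficient condition.

**Main Technical Challenge:** The criteria for $d=1$ limit how fast $g$ grows, drops and oscillates along a line. Such criteria cannot work in high dimension. The functions $\|w\|_2^2$ and $\|w\|_1^2$ are proportional on every line through the origin. Both are squares of norms, and both are easy on a single row. Yet the first sum takes polylogarithmic space, while the second needs $\Omega(\sqrt n)$ bits when $d\ge\sqrt n$.

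There is a second difficulty. For $n=1$ the problem is an arbitrary non-negative estimation problem on $d$ counters. Thus $S_1$ has to appear in the answer, and the question is what summation adds to it.

**Our Results:** We show that the added cost is governed by one quantity, defined directly in terms of $g$.

**Definition 1.3.** *A random vector $\xi\in\{-1,0,1\}^n$ is a* $b$-noise *if $E(\xi_i^2)\le1/b$ and $E(\xi_i\xi_j)=0$ for $i\ne j$. The* independent $b$-noise *has independent symmetric entries with $E(\xi_i^2)=1/b$. A noise* $\epsilon$-disturbs *a matrix $x$ if*
$$P\Big(\Big|g\Big(x_1+\sum_{i\ge2}\xi_ix_i\Big)-g(x_1)\Big|>\epsilon F(x)\Big)>0.1 .$$
*The* bucket number *$B_n(\epsilon,m)$ is the least integer $b\ge 1$ such that the independent $b$-noise $\epsilon$-disturbs no $x$ with $\sum_i\|x_i\|_1\le m$. Requiring this of every $b$-noise defines $B_n^*(\epsilon,m)$.*

Clearly $B_n\le B_n^*\le10n$. The vector $x_1+\sum_{i\ge 2}\xi_ix_i$ is, up to sign, the content of the bucket of row 1 in a CountSketch [11] with $b$ buckets.

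**Theorem 1.4.** *For every $g$, every $n\ge2$ and $0<\epsilon\le1/6$, and with $m'=4n^2dm$,*
$$S_n(6\epsilon,m)\le O(\epsilon^{-2}\log^4n)\cdot B_n(\epsilon,m)\cdot S_1(\epsilon,m),$$
$$S_n(\epsilon,m')\ge\max\{\,S_1(\epsilon,m),\ \Omega(\epsilon)\cdot B_n^*(6\epsilon,m)\,\}.$$
*The implied constants are absolute. Both bounds also hold with $Q$ in place of $S$ throughout.*

We assume no symmetry, monotonicity, smoothness or bound on the range of $g$. The two bounds are taken at accuracies that differ by a constant factor and at stream lengths that differ by a polynomial factor. With this understanding, they agree up to $\mathrm{poly}(1/\epsilon,\log(nmd))$ whenever $S_1$ is that small. For every $g$ they determine the space to within a square. Remark 5.5 shows that no better estimate is possible in terms of $B_n$ and $S_1$ alone.

There are three consequences.

- A zero-one law holds in all dimensions (Theorem 5.2). It has no exceptional class, so it also covers the functions left unclassified in [8].
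- For rows of polylogarithmic dimension, quantum memory saves at most polylogarithmic factors, whatever $g$ is (Corollary 5.3).
- The Rademacher type of any normed space gives a lower bound for its $\ell_p$-sums (Theorem 5.4).

**An Alternative Perspective of Our Results:** The proofs reverse two known constructions. CountSketch is used to design algorithms; we show that any small-space algorithm implies that CountSketch works, even with pairwise independent hashing. Lévy exponents are used in [19] to build sketches; we extract a Lévy exponent from any sketch.

**Informal Ideas:** Hide many light rows behind random shifts, and let an algorithm read them. Its memory learns little about a typical row, so it barely moves when a light vector is added to that row. On the other hand, it must move when we add a vector that can change $g$ noticeably. Averaging the squared displacement over shifts gives a mixture of the functions $1-\cos\langle\theta,w\rangle$. Such a mixture is subadditive on average, up to a constant, under random signs. Hence a sparse signed sum of light rows rarely changes $g$.

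For the algorithm, we run a one-row algorithm inside every bucket. This estimates all the values $g(x_i)$ with small additive error. Recursive halving turns these estimates into an estimate of the sum.

Several ingredients come from earlier work. The information argument follows Bar-Yossef, Jayram, Kumar and Sivakumar [6]; quantum arguments of this kind appear in [15]. The passage from protocols to Hilbert space geometry is due to Andoni, Jayram and Pătraşcu [3] and to Andoni, Krauthgamer and Razenshteyn [5]. The latter paper treats norms, and it also uses duality and the averaging over translations of [1]. Our Lemma 2.3 is a version for arbitrary $g$ that detects changes of relative size $\epsilon$. Placing sketches inside buckets follows [4]. The reduction from sums to heavy elements originates with Indyk and Woodruff [14], and we use the recursive form of Braverman and Ostrovsky [10].

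## 1.1 Roadmap

Section 2 extracts Lévy exponents from algorithms and proves the lower bound. Section 3 analyzes recursive summation from noisy estimates. Section 4 gives the algorithm and completes Theorem 1.4. Section 5 contains the applications.

# 2 Lévy Exponents from Algorithms

Write $\Delta_m=\{w\in\mathbb Z^d:\|w\|_1\le m\}$.

**Definition 2.1.** *Let $\mathcal L$ be the convex cone of functions*
$$\psi(w)=\int_{[-\pi,\pi]^d}\big(1-\cos\langle\theta,w\rangle\big)\,d\mu(\theta)$$
*on $\mathbb Z^d$, where $\mu$ is a finite positive measure. For $\tau\ge0$, a vector $w\in\mathbb Z^d$ is* $(\epsilon,\tau)$-visible *if some $y\in\Delta_m$ satisfies $g(y)\le\tau$ and $|g(y+w)-g(y)|>6\epsilon\tau$.*

The members of $\mathcal L$ are characteristic exponents of symmetric compound Poisson processes.

We describe memory states by density matrices. For classical algorithms these are diagonal, and the next fact is the usual comparison of Hellinger distance with total variation and information.

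**Fact 2.2.** *Let $\rho,\sigma$ be density matrices, and let $h=\|\sqrt\rho-\sqrt\sigma\|$ in the Hilbert–Schmidt norm.*

1. *The acceptance probabilities of any test on $\rho$ and $\sigma$ differ by at most $h$.*
2. *If a fair bit selects $\rho$ or $\sigma$, its mutual information with the selected state is at least $h^2/4$.*

*Proof.* We have $\rho-\sigma=\sqrt\rho(\sqrt\rho-\sqrt\sigma)+(\sqrt\rho-\sqrt\sigma)\sqrt\sigma$. By Cauchy–Schwarz its trace norm is at most $2h$, which proves the first claim.

Put $\bar\rho=(\rho+\sigma)/2$. Let $p_a,q_b$ be the eigenvalues of $\rho,\bar\rho$, and let $c_{ab}$ be the squared overlaps of their eigenvectors. By Jensen's inequality, the relative entropy satisfies
$$D(\rho\|\bar\rho)=\sum_{a,b}p_ac_{ab}\log\frac{p_a}{q_b}\ge-2\log\mathrm{tr}(\sqrt\rho\sqrt{\bar\rho})\ge\|\sqrt\rho-\sqrt{\bar\rho}\|^2 .$$
The same holds for $\sigma$. The mutual information is the average of these two relative entropies, so the second claim follows from the triangle inequality. □

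**Lemma 2.3.** *Let $0<\epsilon\le1/6$, $\tau\ge0$ and $s=Q_n(\epsilon,m')$. Let $\nu$ be a distribution on $\Delta_m$, and let $N\in[n]$ satisfy $N\cdot E_\nu(g)\le\epsilon\tau/10$. Then there is $\psi\in\mathcal L$ such that*
$$\psi(w)\ge1\ \text{ for every $(\epsilon,\tau)$-visible } w,\qquad E_\nu(\psi)\le150s/N .$$

*Proof.* Let $\Gamma=\{0,\dots,nm-1\}^d$. For each $j\in[N]$, independently draw $z_j$ from $\nu$, a uniform $a_j\in\Gamma$, and a fair bit $X_j$. Run an $s$-qubit algorithm on a canonical shortest stream that sets row $j$ to $a_j+X_jz_j$ for all $j\in[N]$. Let $R$ be its memory afterwards. Let $W$ consist of its random string and all pairs $(a_j,z_j)$.

*Light vectors barely move the memory.* The bits $X_j$ are independent given $W$. By the chain rule and data processing,
$$\sum_{j\in[N]}I(X_j;R\mid W)\le I(X_1,\dots,X_N;R\mid W)\le s .$$
Fix $i$ with $I(X_i;R\mid W)\le s/N$, and let $W'$ be $W$ without $(a_i,z_i)$. Let $\rho_u$ be the joint state of $(R,W')$ when row $i$ is set to $u$ and the other rows are drawn as above. Given $(a_i,z_i)=(a,z)$, the bit $X_i$ selects $\rho_a$ or $\rho_{a+z}$. Since $X_i$ is independent of $W$, Fact 2.2 gives
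$$E_{a\in\Gamma,\,z\sim\nu}\,\|\sqrt{\rho_a}-\sqrt{\rho_{a+z}}\|^2\le4s/N. \tag{1}$$

*Visible vectors move it.* Let $w$ be visible with witness $y$, and suppose $u,u+w\in\Gamma$. Apply the following test to $(R,W')$. Continue the stream by subtracting $a_j$ from each row $j\in[N]\setminus\{i\}$ and adding $y-u$ to row $i$. Accept if $|\hat F-g(y)|\le3\epsilon\tau$. The whole stream has length at most $2Ndnm+Nm+m\le m'$.

The rows other than $i$ contribute $Z=\sum_{j\ne i}X_jg(z_j)$ to the final sum $F$, and $E(Z)\le\epsilon\tau/20$. Thus, with probability at least $2/3-1/20=37/60$, both $Z\le\epsilon\tau$ and $|\hat F-F|\le\epsilon F$. Assume this event.

- Starting from $\rho_u$, row $i$ ends at $y$. Then $|\hat F-g(y)|\le Z+\epsilon(\tau+Z)\le3\epsilon\tau$, and the test accepts.
- Starting from $\rho_{u+w}$, row $i$ ends at $y+w$. Acceptance would imply $F\le(1+3\epsilon)\tau/(1-\epsilon)\le2\tau$. This would give $|g(y+w)-g(y)|\le Z+\epsilon F+3\epsilon\tau\le6\epsilon\tau$, contrary to the choice of $y$. So the test rejects.

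The acceptance probabilities differ by at least $14/60>1/5$. By Fact 2.2,
$$\|\sqrt{\rho_u}-\sqrt{\rho_{u+w}}\|^2\ge1/25. \tag{2}$$

*Averaging over shifts.* Put $f(u)=\sqrt{\rho_u}$ for $u\in\Gamma$, and $f(u)=0$ otherwise. Define
$$\psi(w)=\frac{25}{|\Gamma|}\sum_{u\in\mathbb Z^d}\|f(u+w)-f(u)\|^2 .$$
By Parseval's identity the sum equals $(2\pi)^{-d}\int2(1-\cos\langle\theta,w\rangle)\|\hat f(\theta)\|^2d\theta$. Hence $\psi\in\mathcal L$.

Let $w$ be visible. Each $u\in\Gamma$ contributes at least $1/25$ to the sum: this is (2) if $u+w\in\Gamma$, and otherwise the contribution is $1$. Thus $\psi(w)\ge1$.

For $z\in\Delta_m$, at most $2|\Gamma|\,\|z\|_1/(nm)\le2|\Gamma|/n$ points $u$ have exactly one of $u,u+z$ in $\Gamma$. Together with (1), this gives $E_\nu(\psi)\le25(4s/N+2/n)\le150s/N$. □

**Fact 2.4.** *If $\psi\in\mathcal L$ and $\xi$ is a $b$-noise, then for all $z_i\in\mathbb Z^d$,*
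$$E\,\psi\Big(\sum_i\xi_iz_i\Big)\le\frac{2.5}{b}\sum_i\psi(z_i).$$

*Proof.* Fix $\theta$, and choose $t_i\in[-\pi,\pi]$ congruent to $\langle\theta,z_i\rangle$ modulo $2\pi$. The $\xi_i$ are integers, so this replacement changes no cosine. We have $1-\cos t\le t^2/2$ for all $t$, and $1-\cos t\ge2t^2/\pi^2$ on $[-\pi,\pi]$. Therefore
$$E\Big(1-\cos\sum_i\xi_it_i\Big)\le\frac1{2b}\sum_it_i^2\le\frac{\pi^2}{4b}\sum_i(1-\cos t_i).$$
Integrate with respect to $\mu$. □

**Corollary 2.5.** *For $n\ge2$ and $0<\epsilon\le1/6$, we have $B_n^*(6\epsilon,m)\le\lceil75000\,Q_n(\epsilon,m')/\epsilon\rceil$.*

*Proof.* Let $s=Q_n(\epsilon,m')$ and $b\ge75000s/\epsilon$. Fix a $b$-noise $\xi$ and a matrix $x$ as in Definition 1.3. Put $w=\sum_{i\ge2}\xi_ix_i$ and $\tau=F(x)$.

If $\epsilon(n-1)<10$, then $P(w\ne0)\le(n-1)/b\le0.1$ and we are done.

Otherwise apply Lemma 2.3, with $\nu$ uniform on the list $x_2,\dots,x_n$ and $N=\lfloor\epsilon(n-1)/10\rfloor\ge\epsilon(n-1)/20$. We obtain $\sum_{i\ge2}\psi(x_i)\le3000s/\epsilon$. By Fact 2.4, $E\,\psi(w)\le0.1$, so $w$ is visible with probability at most $0.1$. When $w$ is not visible, the choice $y=x_1$ gives $|g(x_1+w)-g(x_1)|\le6\epsilon F(x)$. □

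# 3 Recursive Sums from Noisy Estimates

We need a variant of the recursion of [10]. In this variant each element is counted only at the first level where it is found. All coefficients are then non-negative, so relative errors do not accumulate across levels.

Let $v\in[0,\infty)^n$. Write $v(A)=\sum_{i\in A}v_i$ and $F=v([n])$. For $0<\epsilon\le1/6$, set
$$\phi=\lceil\log n\rceil+5,\qquad k=\lceil32000\,\phi/\epsilon^2\rceil,\qquad\eta=\frac1{20\phi k}.$$
Let $h^1,\dots,h^\phi$ be independent vectors, each consisting of $n$ pairwise independent fair bits. Define
$$A_0=[n],\qquad A_{j+1}=\{i\in A_j:h_i^{j+1}=1\},\qquad F_j=v(A_j).$$

**Definition 3.1.** *Non-negative numbers $(w_i^j)_{i\in A_j}$ are* good estimates *at level $j$ if $|w_i^j-v_i|\le3\epsilon v_i+\epsilon\eta F_j$ for all $i\in A_j$.*

Suppose that for each $j<\phi$, estimates are produced from $A_j$ using fresh randomness. Suppose also that for every fixed $A_j$ they are good with probability at least $1-1/(20\phi)$.

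Let $L_j$ consist of the $k$ members of $A_j$ with the largest estimates, or of all of $A_j$ if $|A_j|\le k$. Put $T_j=L_j\setminus\bigcup_{t<j}L_t$, and define
$$Y_\phi=0,\qquad Y_j=2Y_{j+1}+\sum_{i\in T_j}w_i^j. \tag{3}$$

**Lemma 3.2.** *$P(|Y_0-F|>6\epsilon F)\le0.2$.*

*Proof.* If $F=0$, good estimates are all zero. So assume $F>0$, and define
$$M_j=\sum_{t<j}2^tv(T_t)+2^j\,v\Big(A_j\setminus\bigcup_{t<j}L_t\Big),\qquad U_j=A_j\setminus\bigcup_{t\le j}L_t .$$
Then $M_0=F$ and
$$M_{j+1}-M_j=2^j\sum_{i\in U_j}(2h_i^{j+1}-1)v_i .$$
Let $\mathcal E_j$ be the event that level $j$ is good and $2^jF_j\le20F$. Both $\mathcal E_j$ and $U_j$ are determined by levels $0,\dots,j$, which are independent of $h^{j+1}$.

Suppose that $\mathcal E_j$ holds and $i\in U_j$. The estimate $w_i^j$ is at most the average estimate on $L_j$. Hence $w_i^j\le1.5F_j/k+\epsilon\eta F_j$, and so
$$v_i\le2(w_i^j+\epsilon\eta F_j)\le4F_j/k .$$
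Conditioned on levels $0,\dots,j$, the variable $D_j=\mathbf 1_{\mathcal E_j}(M_{j+1}-M_j)$ therefore has mean zero. By pairwise independence, its conditional variance is at most $4^j\cdot4F_j^2/k\le1600F^2/k$. The $D_j$ are martingale differences, so Chebyshev's inequality gives
$$P\Big(\Big|\sum_{j<\phi}D_j\Big|>\epsilon F\Big)\le\frac{1600\,\phi}{k\epsilon^2}\le\frac1{20}.$$

We exclude three more events.

- The sequence $2^jF_j$ is a non-negative martingale. By Doob's inequality it exceeds $20F$ with probability at most $1/20$.
- Some level fails to be good with probability at most $1/20$.
- The set $A_\phi$ is non-empty with probability at most $n2^{-\phi}\le1/32$.

The four probabilities sum to less than $0.2$. Outside these events, every $\mathcal E_j$ holds, $|M_\phi-F|\le\epsilon F$, and $M_\phi=\sum_j2^jv(T_j)$. Consequently
$$|Y_0-M_\phi|\le3\epsilon M_\phi+\sum_{j<\phi}2^jk\epsilon\eta F_j\le3\epsilon(1+\epsilon)F+\epsilon F\le5\epsilon F ,$$
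and the lemma follows. □

# 4 A Generic Algorithm

Let $\mathcal A$ be a one-row algorithm for $g$ with accuracy $\epsilon$ and error probability $1/20$. Taking the median of a constant number of copies, we may assume that it uses $O(S_1(\epsilon,m))$ bits. We may also assume that its output is non-negative. Put $b=B_n(\epsilon,m)$ and $G=\lceil40/\eta\rceil$.

A *table* for a set $A\subseteq[n]$ uses three independent random functions
$$\alpha:[n]\to[G],\qquad\beta:[n]\to[b],\qquad\sigma:[n]\to\{-1,1\}.$$
Its cells are indexed by $[G]\times[b]$. An update to a row $i\in A$ is multiplied by $\sigma(i)$ and sent to the cell $(\alpha(i),\beta(i))$. Each cell runs one copy of $\mathcal A$ on the updates it receives, and another copy on their negatives. If the cell of $i$ has total $y$, the table's *reading* for $i$ is the resulting estimate of $g(\sigma(i)y)$.

---

**Algorithm 4.1.** *Cascaded Sum$(g,\epsilon)$*

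1. Generate the sets $A_0\supseteq A_1\supseteq\dots\supseteq A_\phi$ of Section 3.
2. For each $j<\phi$, maintain $O(\log n)$ independent tables for $A_j$.
3. At the end of the stream, let $w_i^j$ be the median of the readings for $i$ at level $j$.
4. Compute $Y_0$ by (3), and output it.

---

**Theorem 4.2.** *Algorithm 4.1 outputs a $(1\pm6\epsilon)$-approximation of $F(x)$ with probability at least $0.8$. It uses $O(\epsilon^{-2}b\log^4n)$ copies of $\mathcal A$.*

*Proof.* Put $v_i=g(x_i)$. Fix a level $j$, the set $A_j$, an index $i\in A_j$ and one table. Let
$$J=\{l\in A_j\setminus\{i\}:\alpha(l)=\alpha(i)\}.$$
By Markov's inequality, $v(J)\le20F_j/G\le\eta F_j/2$ with probability at least $0.95$.

The reading for $i$ is an estimate of
$$\gamma=g\Big(x_i+\sum_{l\in J}\xi_lx_l\Big),\qquad\xi_l=\sigma(i)\sigma(l)\mathbf 1[\beta(l)=\beta(i)].$$
The $\xi_l$ are entries of an independent $b$-noise, and they are independent of $J$. Apply Definition 1.3 to the matrix whose first row is $x_i$, followed by the rows in $J$ and by zero rows. With probability at least $0.9$ we get $|\gamma-v_i|\le\epsilon(v_i+v(J))$. Also, with probability at least $0.95$ the reading is within $\epsilon\gamma$ of $\gamma$.

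Thus, with probability at least $0.8$, the reading differs from $v_i$ by at most
$$\epsilon v_i+(1+\epsilon)\epsilon(v_i+\eta F_j/2)\le3\epsilon v_i+\epsilon\eta F_j .$$
By the Chernoff and union bounds, the medians are good estimates with probability at least $1-1/(20\phi)$. Correctness now follows from Lemma 3.2.

There are $O(\log^2n)$ tables. Each contains $2Gb$ copies of $\mathcal A$, and $G=O(\epsilon^{-2}\log^2n)$. □

*Proof of Theorem 1.4.* The upper bound is Theorem 4.2. It applies to a quantum $\mathcal A$ as well, since each copy is measured only once, at the end. For the lower bound, an algorithm for $n$ rows is also an algorithm for one row, and Corollary 2.5 gives the other term. □

**Remark 4.3.** Suppose that $\alpha,\beta,\sigma$ are only pairwise independent. The $\xi_l$ still form a $b$-noise, so Theorem 4.2 remains true for any $b\ge B_n^*(\epsilon,m)$. After rounding $b$ and $G$ up to powers of two, the algorithm can store all its hash functions within its space bound. By Corollary 2.5, this version is also within a square of optimal. It needs no free randomness beyond that of $\mathcal A$, and it is a linear sketch whenever $\mathcal A$ is.

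# 5 Tractable Functions and Normed Spaces

**Definition 5.1.** *Consider a family of functions $g$, of possibly different dimensions $d$. A quantity is* small *if it is at most $(\epsilon^{-1}\log(2nmd))^C$ for all members of the family, all $n,m$ and all $\epsilon\le1/6$, with one constant $C$. The family is* tractable *if $S_n(\epsilon,m)$ is small. It is* polynomially bounded *if there is a constant $c>0$ such that $(2d\|w\|_1)^{-c}\le g(w)\le(2d\|w\|_1)^c$ for all members and all $w\ne0$.*

**Theorem 5.2.** *A family is tractable if and only if $S_1$ and $B_n$ are small.*

*A polynomially bounded family is tractable if and only if $S_1$ is small and, for all $g,m,\epsilon$, the following conditions hold with $D=(\epsilon^{-1}\log(2md))^{O(1)}$:*

1. *Some $\psi\in\mathcal L$ satisfies $g\le\psi\le Dg$ on $\Delta_m$.*
2. *$|g(y+w)-g(y)|\le\epsilon\max\{g(y),Dg(w)\}$ for all $y,w\in\Delta_m$.*

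Condition 2 is a multivariate form of the predictability condition of [8]. Condition 1 takes the place of their growth conditions.

*Proof.* The first statement is immediate from Theorem 1.4.

*The conditions are sufficient.* Let $w=\sum_{i\ge2}\xi_ix_i\in\Delta_m$, where $\xi$ is a $b$-noise and $b=\lceil25D^2\rceil$. By Condition 1 and Fact 2.4,
$$E\,g(w)\le E\,\psi(w)\le2.5DF(x)/b .$$
So $Dg(w)\le F(x)$ with probability at least $0.9$. Condition 2 then gives $B_n(\epsilon,m)\le b$.

*Condition 2 is necessary.* By tractability, we can choose $n=(\epsilon^{-1}\log(2md))^{O(1)}$ with $150\,Q_n(\epsilon/6,m')<n$. Take $D\ge60n/\epsilon$ and $\tau=\max\{g(y),Dg(w)\}$. Apply Lemma 2.3 with accuracy $\epsilon/6$, with $N=n$, and with $\nu$ concentrated at $w$. It gives $\psi(w)<1$. Hence $w$ is not $(\epsilon/6,\tau)$-visible, and so $|g(y+w)-g(y)|\le\epsilon\tau$.

*Condition 1 is necessary.* Take $n=\lceil(2dm)^{2c}\rceil$, and rescale $g$ so that $1\le g\le n$ on $\Delta_m\setminus\{0\}$. Let $s=Q_n(1/6,m')$. For $\tau>0$, let $\mathcal K_\tau$ be the convex set of all $\psi\in\mathcal L$ with $\psi(w)\ge1$ whenever $g(w)>\tau$. Every such $w$ is $(1/6,\tau)$-visible, with witness $y=0$.

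We claim that for each distribution $\nu$ on $\Delta_m$, some $\psi\in\mathcal K_\tau$ satisfies
$$E_\nu(\psi)\le18000\,s\,(a+1/n),\qquad\text{where } a=E_\nu(g)/\tau .$$
If $a>1/60$, take $\psi(w)=\mathbf 1[w\ne0]$, which corresponds to the uniform probability measure $\mu$. Otherwise apply Lemma 2.3 with $N=\min\{n,\lfloor1/(60a)\rfloor\}$, read as $n$ when $a=0$. The claim follows because $1/N\le120a+1/n$.

The distributions $\nu$ form a finite-dimensional simplex. By the minimax theorem, a single $\psi_\tau\in\mathcal K_\tau$ satisfies $\psi_\tau\le18000\,s\,(g/\tau+2/n)$ on all of $\Delta_m$. Define
$$\psi=2\sum_\tau\tau\,\psi_\tau ,$$
where $\tau$ ranges over the powers of two in $[1/2,n)$.

For non-zero $w\in\Delta_m$, one of these $\tau$ lies in $[g(w)/2,g(w))$, so $\psi(w)\ge g(w)$. Since $\sum\tau\le2n$ and $g(w)\ge1$, we also have $\psi(w)\le O(s\log n)\,g(w)$. By tractability, $s\log n$ is polylogarithmic in $md$. □

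Combining the classical upper bound with the quantum lower bound gives the next statement.

**Corollary 5.3.** *For every $g$, every $n\ge2$ and $\epsilon\le1/36$,*
$$S_n(36\epsilon,m)\le O(\epsilon^{-3}\log^4n)\cdot S_1(6\epsilon,m)\cdot Q_n(\epsilon,m').$$
*Here $S_1\le d\lceil\log(2m+1)\rceil$, since one row can be stored exactly.*

We turn to norms. Let $\|\cdot\|$ be a norm on $\mathbb R^d$ with $\|w\|_\infty\le\|w\|\le\|w\|_1$. Every norm has this form in an Auerbach basis. For independent fair signs $\sigma_i$ and a fixed $p\ge1$, define
$$t(r)=\max_{\|u_1\|,\dots,\|u_r\|\le1}E\Big\|\sum_{i\le r}\sigma_iu_i\Big\|,\qquad\lambda=\max_{r\in[n]}\frac{\min\{n,\,t(r)^p\}}r\ \ge 1 .$$

**Theorem 5.4.** *Let $g(w)=\|w\|^p$, $n\ge2$ and $\epsilon\le 1/6$. Then*
$$S_n(6\epsilon,m)\le\lambda\cdot S_1(\epsilon,m)\cdot(\epsilon^{-1}\log n)^{O_p(1)} .$$
*Conversely, $Q_n(\epsilon,m)=\Omega_p(\lambda)$ whenever $\epsilon\le8^{-p}/6$ and $m\ge80n^4d^3$.*

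The upper bound is essentially that of [4], with a different measure of type. We derive it here to show that one parameter appears on both sides.

*Proof. Upper bound.* By Theorem 1.4 it suffices to bound $B_n$. The function $t$ is non-decreasing and subadditive, and $t(r)\le r$. By homogeneity, assume $F(x)=1$. Fix $0<\delta<1$, let $b=\lceil2\lambda/\delta^2\rceil$, and let $w=\sum_{i\ge2}\xi_ix_i$ for the independent $b$-noise.

For each power of two $a\in[1/n,1]$, consider the rows $i\ge2$ with norm in $(a/2,a]$. Their number $N$ is at most $\min\{n,(2/a)^p\}$. They contribute at most $a\,E\,t(K)$ to $E\|w\|$, where $K$ is binomial with mean $N/b$. Put $r=\lfloor\delta N/\lambda\rfloor$.

- If $r=0$, the contribution is at most $N/b\le\delta$.
- If $r\ge1$, then $\min\{n,t(r)^p\}\le\lambda r\le\delta N<n$, so $t(r)\le2\delta^{1/p}/a$. Moreover $E(K)\le r$ and $t(K)\le(1+K/r)t(r)$. The contribution is therefore at most $4\delta^{1/p}$.

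The remaining rows have norm below $1/n$ and contribute at most $1/b\le\delta$. Hence $E\|w\|\le4\delta^{1/p}(\log n+2)$.

Choose $\delta^{1/p}=\epsilon/(40p2^p(\log n+2))$. With probability at least $0.9$ we have $\|w\|\le\epsilon/(p2^p)$, and then $\big|\|x_1+w\|^p-\|x_1\|^p\big|\le\epsilon$. Thus $B_n(\epsilon,m)\le\lambda\cdot O_p(\epsilon^{-1}\log n)^{2p}$.

*Lower bound.* We may assume $\lambda\ge2$. Let $r$ attain $\lambda$, let $u_1,\dots,u_r$ attain $t=t(r)\ge1$, and put $b=\lfloor\lambda/2\rfloor$. Then $br\le\min\{n,t^p\}/2$.

Put $\Lambda=10rd$, and round each $\Lambda u_i$ coordinatewise to $z_i\in\mathbb Z^d$. Then $\|z_i-\Lambda u_i\|\le\Lambda/(20r)$. Let $x$ contain $b$ copies of the list $z_1,\dots,z_r$, with its first row and all remaining rows zero. We have
$$F(x)\le(2\Lambda t)^p,\qquad\sum_i\|x_i\|_1\le20n^2d^2 .$$

Choose one copy uniformly, give its rows independent fair signs, and set $\xi_i=0$ elsewhere. This is a $b$-noise. The Khinchin–Kahane inequality with the constant of Latała and Oleszkiewicz [17] states that, in every normed space,
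$$E\Big\|\sum\sigma_iu_i\Big\|^2\le2\Big(E\Big\|\sum\sigma_iu_i\Big\|\Big)^2 .$$
By the Paley–Zygmund inequality, $\|\sum\sigma_iu_i\|\ge t/2$ with probability at least $1/8$. In that case $\|\sum\sigma_iz_i\|>\Lambda t/4$, so $g(\sum\sigma_iz_i)>8^{-p}F(x)$.

Therefore $B_n^*(8^{-p},20n^2d^2)>b$. Corollary 2.5, with accuracy $8^{-p}/6$, completes the proof. □

**Remark 5.5.** Both ends of Theorem 1.4 are attained. Fix $p>2$, a small constant $\epsilon$ and a sufficiently large polynomial $m$, and ignore polylogarithmic factors. The $p$-th frequency moment of $N$ counters takes space $N^{1-2/p}$ [6, 14], and $t(r)=\Theta_p(\sqrt r)$ in $\ell_p$.

Consider $g(w)=\|w\|_p^p$ on $\mathbb Z^d$, and $g(u,w)=|u|^p+\|w\|_p^2$ on $\mathbb Z\times\mathbb Z^d$. Both have $B_n\approx n^{1-2/p}$ and $S_1\approx d^{1-2/p}$. The first sum is a frequency moment of $nd$ counters, so it needs space $B_n\cdot S_1$. In the second, the two terms can be summed separately by Theorem 5.4, so space $\max(B_n,S_1)$ suffices.
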